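\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mg}{\mathcal G}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\Inert}{Inert}
\DeclareMathOperator{\Simp}{Simp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Graded automorphisms and finite order generation]{Graded automorphisms of graph groupoids and the finite order generation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the graded automorphisms of the groupoid of a finite primitive graph that act trivially on the graded Grothendieck group of its Leavitt path algebra. Modulo inner automorphisms, they form the group of inert automorphisms of the associated shift of finite type. We prove that, for every mixing shift of finite type, Nasu's simple automorphisms have finite index in this group. This establishes the virtual finite order generation conjecture.

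For full shifts we prove that the index is one. Hence the automorphism group of a full shift is generated by partial shifts and involutions, and the graded outer automorphism group of the groupoid of a Leavitt algebra is generated by involutions.
\end{abstract}

\maketitle

\section{Introduction}

Hazrat \cite{Haz} proposed the graded Grothendieck group $K_0^{\gr}$ as a classifying functor for Leavitt path algebras. Ara, Hazrat, Li and Sims \cite{AHLS} computed it for an arbitrary graph $E$, by treating $L_K(E)$ as the Steinberg algebra of a graded groupoid $\mg_E$. A proposed classifying functor raises two questions: which maps of the invariant lift, and how far is a lift from being unique?

Much is known about the first question. Pointed positive module maps lift to graded homomorphisms \cite{Ar,Vas}. Isomorphisms need not lift to isomorphisms, since Bilich and Dor-On \cite{BD} have identified graded Morita equivalence with strong shift equivalence. As for the second, Ara and Pardo \cite{AP} showed that lifts need not be unique up to inner automorphisms. This leaves the problem of describing the automorphisms that $K_0^{\gr}$ does not see.

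For automorphisms of $\mg_E$ this is an old problem of symbolic dynamics. An automorphism of a shift of finite type $X$ is \emph{inert} if it acts trivially on the dimension group. The evident examples permute parallel edges in some graph presenting $X$. They generate Nasu's group $\Simp(X)$ of \emph{simple} automorphisms \cite{Na}, which is generated by involutions. The finite order generation problem asks whether the inert group $\Inert(X)$ is generated by elements of finite order; see \cite{BLR,Bo08,BS}.

Wagoner \cite{Wa90} proved that an inert automorphism is a product of finite order automorphisms of a high power of the shift; see also \cite{Bo88,HKS}. Boyle and Fiebig \cite{BF} studied the problem on finite subsystems. Kim, Roush and Wagoner \cite{KRW97} found a mixing shift for which the answer is negative, because of an obstruction on finitely many periodic points. Two cases remained. One is the original case of full shifts. The other is the \emph{virtual finite order generation conjecture} \cite{Bo08}, which says that for mixing $X$ the elements of finite order generate a subgroup of finite index in $\Inert(X)$.

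In this paper we settle both, in a stronger form. We prove (Theorem~\ref{main}) that \emph{for every mixing shift of finite type $X$ there is an $n$ such that every inert automorphism fixing the points of period at most $n$ is simple}, and that \emph{every inert automorphism of a full shift is simple}. Specialising to Leavitt path algebras, this describes the kernel of the action of the graded automorphisms of $\mg_E$ on $K_0^{\gr}(L_K(E))$, up to finite index in general and exactly for the Leavitt algebras (Theorem~\ref{leavitt}). We do not consider automorphisms of $L_K(E)$ that move the diagonal.

We use the description of conjugacies by elementary operations on polynomial matrices, due to Kim, Roush and Wagoner and to Boyle and Wagoner \cite{KRW97,BW}. An inert automorphism gives a loop of nonnegative matrices which can be contracted through matrices with signed entries. We show that a signed matrix still defines a shift, canonically up to simple automorphisms, when its negative part is small in a weighted norm. We then show that the loop can be contracted through such matrices. The latter is a controlled form of the equality $K_2(\Z[t])=K_2(\Z)$, which we prove by rounding real homotopies in a ring of convergent integer series of the kind studied by Harbater \cite{Ha}. The passage from local to global cocycles follows van Est \cite{vE}, and the use of affine groups follows Suslin \cite{Su}. The $K$-theory of truncated polynomial rings was brought into the subject by Wagoner \cite{Wa00}.

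The paper is organised as follows. Section~\ref{s2} gives criteria for an automorphism to be simple. In Section~\ref{s3} we reduce to automorphisms induced from a proper subsystem. Section~\ref{s4} contains the controlled $K$-theory, and is independent of the dynamics. In Section~\ref{s5} we attach shifts to signed matrices, and in Section~\ref{s6} we prove the main theorem. Section~\ref{s7} applies it to Leavitt path algebras.

\section{Presentations and simple automorphisms}\label{s2}

\subsection{Presentations and moves}\label{moves}
We refer to \cite{LM,BS} for background. Put $\Lambda=\Z[t,t^{-1}]$. Inequalities and absolute values of series are taken coefficientwise, and $\ord$ denotes the lowest degree. We write $e_{ij}(p)=I+pE_{ij}$ for $i\ne j$.

A \emph{presentation} is a finite directed graph whose edges have integer lengths and whose cycles have positive length. We identify it with a matrix $A\ge0$ over $\Lambda$, an edge $i\to j$ of length $k$ contributing $t^k$ to $A_{ij}$. It is \emph{primitive} if it is strongly connected and its cycle lengths have greatest common divisor $1$. Isolated vertices may be added freely.

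A point of $X(A)$ is a bi-infinite path with an integer time at each visit to a vertex, the time increasing along each edge by its length. The shift translates the times. After conjugating $A$ by a diagonal matrix of powers of $t$, all lengths are nonnegative, so $X(A)$ is a shift of finite type.

A \emph{symmetry} of $X(A)$ permutes parallel edges of equal length. The group $\Simp(X)$ is generated by the automorphisms of $X$ that are conjugate to symmetries. We write $\varphi\approx\psi$ if two conjugacies differ by a simple automorphism. This relation is compatible with composition.

A \emph{row move} replaces an edge $i\to j$ of length $k$, where $i\neq j$, by its concatenations with the edges leaving $j$. It changes $I-A$ to $e_{ij}(t^k)(I-A)$ and induces a conjugacy. Dually, a \emph{column move} changes $I-A$ to $(I-A)e_{ji}(t^k)$. In both cases we call $j$ the \emph{pivot} and $i$ the \emph{target}. A \emph{chain} is a sequence of moves, inverse moves and symmetries. Every conjugacy is induced by a chain \cite{BW}.

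For instance, suppose that row $i$ of $A$ is $a+b$ and that $z$ is isolated. We can split $i$ into $i$ and $z$ in three stages.
\begin{enumerate}
\item Give $z$ the outgoing edges $b$. These inverse moves have pivot $z$.
\item Replace the edges $b$ at $i$ by an edge $i\to z$ of length zero. The pivot is $z$.
\item Concatenate this edge with the edges entering $i$. The pivot is $i$ and the target is $z$.
\end{enumerate}
Taking $a=0$ and then removing the edges into the sink $i$ renames $i$ as $z$.

Let $G(A)$ and $G'(A)$ be the cokernels of $M=I-A$ on columns and on rows. They are the two dimension modules of $X(A)$. A chain gives an equation $UMV=M'$, and $U$ and $V$ induce the usual isomorphisms of dimension modules. Thus a closed chain is inert exactly when
\begin{equation}\label{inert}
U=I+MY,\quad\text{equivalently}\quad V^{-1}=I+YM,
\end{equation}
for some matrix $Y$ over $\Lambda$.

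\subsection{Markers}
Divide the vertices into a set $\Omega$ of \emph{markers} and a set $H$ of \emph{hidden} vertices. The \emph{couplings} are the columns of $A_{H\Omega}$ and the rows of $A_{\Omega H}$. They have classes in $G(A_H)$ and $G'(A_H)$. The \emph{first passage matrix} is
\[
A_\Omega+A_{\Omega H}(I-A_H)^{-1}A_{H\Omega}.
\]
An \emph{expansion} is a move with hidden pivot and with target in $\Omega$.

The visits to $\Omega$ cut a point into \emph{stretches}. A conjugacy is \emph{marked} if it preserves the visits to each marker and the image of each stretch depends only on that stretch. It then restricts to a conjugacy of the hidden shifts. Chains with hidden pivots are marked.

\begin{lem}\label{marker}
\begin{enumerate}
\item Every conjugacy from $X(A_H)$ to the shift of another presentation extends to a chain with hidden pivots starting at $A$.
\item Presentations with the same hidden part, the same classes of couplings and the same first passage matrix are joined by expansions and their inverses.
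\item A marked automorphism whose restriction is simple is simple. If every marker is visited by some point, every marked conjugacy is $\approx$ a chain with hidden pivots.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is essentially Nasu's masking lemma \cite{Na}. Moves and symmetries extend directly. Consider an inverse row move, so that $I-A_H=e(I-A_H')$ with $e=e_{ij}(t^k)$. Expand every edge of $u=A_{H\Omega}$ once, replacing $u$ by $A_Hu$. Since $e^{-1}A_Hu=(A'_H-t^kE_{ij})u\ge0$, the inverse move now extends. Columns are dual.

(2) Let $u-u'=(I-A_H)(y_+-y_-)$, where $y_\pm\ge0$ have disjoint supports. Then
\[
u-(I-A_H)y_+=u'-(I-A_H)y_-,
\]
and this is nonnegative because a negative term would lie in both supports. If $y_+\ne0$, some monomial of $y_+$ occurs in $u$; otherwise $y_+\le A_Hy_+$, which is impossible as cycles have positive length. Expanding this edge and repeating, we reach the displayed coupling from $u$, and likewise from $u'$. Treat the rows in the same way. The blocks on $\Omega$ then agree, since the first passage matrices do.

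(3) By (1), a simple automorphism of $X(A_H)$ extends to a simple marked automorphism. So in both statements we may assume that the restriction is the identity of a common hidden part. By uniform continuity, a long stretch is then altered only near its ends, and the alteration at an end depends only on a bounded part of that end. Expand the couplings until these parts, and all short stretches, are single edges. The conjugacy becomes a bijection of edges preserving endpoints and lengths.
\end{proof}

\subsection{Triangular equivalences}
Let $\p$ be an ordered partition of the vertices. An equivalence $M'=UMV$ is \emph{$\p$-triangular} if $U$ is block lower triangular, $V$ is block upper triangular, and their diagonal blocks are identities. A move is $\p$-triangular when its pivot lies in an earlier part than its target. If $M=I-A$ for a presentation $A$, the leading blocks of $M$ are invertible over $\Z((t))$, so $M$ and $M'$ determine $U$ and $V$.

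\begin{lem}\label{triangular}
A $\p$-triangular equivalence over $\Lambda$ between presentations is realised by a chain of $\p$-triangular moves. The resulting conjugacy is unique up to $\approx$. If an equivalence is triangular for two total orders, both give the same conjugacy up to $\approx$.
\end{lem}

\begin{proof}
Induct on the number of parts, taking the last part as $\Omega$. Existence follows from Lemma~\ref{marker}(1) and (2). A closed triangular chain is marked and restricts to a closed triangular chain, so it is simple by Lemma~\ref{marker}(3).

The orders for which a given equivalence is triangular are the linear extensions of a partial order. Any two are joined by transpositions of adjacent incomparable vertices. For such a transposition, the equivalence is triangular for the partition merging those two vertices, and a chain for that partition serves for both orders.
\end{proof}

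Call a signed matrix $M$ over $\Lambda$ \emph{$\p$-positive} if it is $\p$-triangularly equivalent to $I-A$ for a presentation $A$. By Lemma~\ref{triangular}, the shift $X_\p(M)=X(A)$ is determined up to a conjugacy that is unique up to $\approx$. It is functorial for $\p$-triangular equivalences, and it does not change when $\p$ is refined.

\begin{lem}\label{criterion}
Let $A$ be a signed matrix over $\Lambda$ such that $A_H$ is a presentation. Suppose that the first passage matrix is nonnegative with cycles of positive length, and that $(I-A_H)^{-1}A_{H\Omega}$ and $A_{\Omega H}(I-A_H)^{-1}$ are nonnegative in all large degrees. Then $I-A$ is $(H\,|\,\Omega)$-positive.
\end{lem}

\begin{proof}
We may assume that the lengths in $A_H$ are nonnegative. Let $u=A_{H\Omega}$, and let $y$ be the truncation of $(I-A_H)^{-1}u$ at a large degree $d$. Then $u-(I-A_H)y$ is the part of $A_Hy$ of degree greater than $d$, so it is nonnegative. Treat the rows dually. Further expansions make the block on $\Omega$ agree with the first passage matrix up to any given degree, and add only nonnegative terms to it.
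\end{proof}

If $A_H$ is primitive with growth rate $\lambda$, the condition on a coupling holds whenever its value at $1/\lambda$ pairs positively with the corresponding Perron vector of $A_H(1/\lambda)$.

\section{Reduction to a proper subsystem}\label{s3}

Let $X=X(tA)$, where $A\neq(1)$ is a primitive integer matrix. Fix a proper mixing subshift of finite type $Z_0\subset X$ of positive entropy which visits every vertex. Let $Y_m$ be the shift of the presentation with one vertex and two loops of length $m$. By Krieger's embedding theorem \cite{Kr}, we can fix $n$ such that $Y_m$ embeds properly in $Z_0$ for every $m>n$. We also require $Z_0$ to contain an orbit $\gamma$ of length at most $n$.

\subsection{Periodic points}
The next lemma is close to results in \cite{Bo88,BF}. We need a hypothesis that passes from $Z_0$ to every larger shift.

\begin{lem}\label{periodic}
Let $Z$ be a mixing shift of finite type in which $Y_m$ embeds properly. If $\psi\in\Inert(Z)$ fixes the points of period less than $m$, then some $\psi'\approx\psi$ fixes the points of period at most $m$.
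\end{lem}

\begin{proof}
Inert automorphisms satisfy the sign-gyration compatibility condition \cite{KRW92}. Since $\psi$ fixes all shorter orbits, its $m$th gyration number is zero. Its action on the points of least period $m$ is therefore a product of exchanges $\sigma^ip\leftrightarrow\sigma^ip'$ of two orbits.

In Krieger's theorem the embedding can be prescribed on finitely many periodic orbits (see the proof in \cite[\S10.1]{LM}). So we can embed $Y_m$ with its two loops representing $p$ and $p'$. By Lemma~\ref{marker}(1), $Z$ has a presentation containing these loops at one vertex. Exchange the loops wherever the preceding and following edges are also among them. This condition is preserved by the exchange, so we obtain a symmetry of a split graph. Among the points of period at most $m$, it moves only the two given orbits.
\end{proof}

\subsection{An invariant marker}
Write $[i]$ for the class of a vertex $i$ in either dimension module.

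\begin{lem}\label{twins}
Let $i\ne j$ be vertices of a presentation $T$ with $[i]=[j]$ in both $G(T)$ and $G'(T)$. Suppose that $g=(I-T)^{-1}-I$ satisfies $g_{ii}=g_{ij}=g_{ji}=g_{jj}$. Then there is a simple automorphism which is a marked conjugacy from the marker $i$ to the marker $j$, and which fixes the points visiting neither.
\end{lem}

\begin{proof}
Column $i$ minus column $j$ of $(I-T)^{-1}$ is a vector $y$ over $\Lambda$ with $y_i=1$ and $y_j=-1$. So column $i$ minus column $j$ of $T$ is a $\Lambda$-combination of the columns of $I-T$ outside $\Omega=\{i,j\}$. The same holds for rows. As in Lemma~\ref{marker}(2), expansions make the two columns equal and the two rows equal. Exchanging $i$ and $j$ is then a symmetry, once they are replaced by two parallel edges of length zero.
\end{proof}

\begin{prop}\label{reduction}
Let $\varphi\in\Inert(X)$ be nontrivial and fix the points of period at most $n$. Then $X$ has a presentation with a single marker, whose hidden part is primitive and presents a subshift $Z\supseteq Z_0$, and there is a marked automorphism $\varphi'\approx\varphi$ whose restriction to $Z$ is inert and fixes the points of period at most $n$.
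\end{prop}

\begin{proof}
\emph{Step 1: a marker and its image.} Let $L$ be a coding range for $\varphi^{\pm1}$. Every proper subshift of $X$ lies in a proper mixing subshift of finite type \cite[\S26]{DGS}. Choose one, $W$, containing $Z_0$ and $\varphi^{\pm1}(Z_0)$.

There is a point $x_1$, asymptotic to $\gamma$ in both directions, such that $x_0=\varphi^{-1}x_1$, $x_1$ and $x_2=\varphi x_1$ lie outside $W$ and $x_2$ is not in the orbit of $x_1$. Indeed, comparing the first departures from $\gamma$ shows that $x_2=\sigma^dx_1$ forces $|d|\le L$. Since $\varphi$ is not a power of $\sigma$, we are thus imposing finitely many open dense conditions on a dense set of points.

Let $a$ be a large multiple of the length of $\gamma$. Let $y_1$ be the set of points which agree with $x_1$ on $[-a,a)$, and whose adjacent words of length $\ell$ on the left and right lie in fixed sets $\mathcal L$ and $\mathcal R$. We take these words to continue the tails of $x_1$ within $Z_0$. Let the vector $u$ count the initial vertices of $\mathcal L$, and let $v$ count the terminal vertices of $\mathcal R$. Any positive integer vectors can occur. We choose them generically, so that the reduced denominator of $v(I-tA)^{-1}u$ is the generator $q$ of the annihilator of $G(tA)\otimes\Q$.

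The sets $y_0=\varphi^{-1}y_1$ and $y_2=\varphi y_1$ have the same product form, with central words taken from $x_0$ and $x_2$ and with margins of length $\ell'=\ell+2L$. For large $a$, the sets $y_1$ and $y_2$ are disjoint and visits to their union are more than $2\ell'$ apart. Pass to a higher block graph in which both are sets of vertices. Replace the set $y_i$ by one vertex, whose incoming edges are the paths of length $\ell'$ into $y_i$ with the right margin forgotten, and dually for outgoing edges. After discarding unused vertices we have a primitive presentation $T$ of $X$ with vertices $y_1,y_2$. The map $\varphi$ is a marked conjugacy from the marker $y_1$ to the marker $y_2$. For large $a$:
\begin{enumerate}
\item[(a)] the coefficients of the four first passage series $f_{ij}$ of $\{y_1,y_2\}$ tend to infinity;
\item[(b)] in every large length there is a first return loop at $y_1$ which avoids $y_2$ and whose image avoids $y_1$.
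\end{enumerate}
To see this, note that each $y_i$ contains a point whose $W$-forbidden words lie within a distance of the origin independent of $a$. Join central blocks of two such points by an arbitrary word of $W$. The result can visit $y_0\cup y_1\cup y_2$ only within a bounded distance of the two centres. By the choice of $x_1$, no unwanted visit occurs there when $a$ is large.

\emph{Step 2: a common twin.} Let $\mathsf G=(I-T)^{-1}$, writing $\mathsf G_{ij}$ for the entry at $(y_i,y_j)$. Since $\varphi$ is marked, $\mathsf G_{11}=\mathsf G_{22}$. Since it is also inert, Lemma~\ref{marker}(3) gives $[y_1]=[y_2]$ in both modules. Hence $\mathsf G_{11}-\mathsf G_{12}$ and $\mathsf G_{11}-\mathsf G_{21}$ are polynomials, of degree at most $d$, say.

Fix a large $b>d$, and let $c$ be much larger. After expansions, insert a vertex $z_1$ at the middle of a loop of length $2c$ as in (b), a vertex $z_2$ at the middle of its image, and a vertex $w$ at the middle of such a loop of length $2b$. Call the result $T_1$. Then $\varphi$ is marked from $z_1$ to $z_2$. Put
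\[
\xi=t^{2c}(\mathsf G_{11}-\mathsf G_{12}),\qquad \zeta=t^{2c}(\mathsf G_{11}-\mathsf G_{21}).
\]
Form a signed matrix $T_2$ by splitting the row of $w$ in two, giving one piece $w'$ the row
\[
(\text{row $z_1$ of }T_1)+\xi\,(\text{row $z_2$ of }I-T_1).
\]
Form $T_3$ by splitting the column of $w'$ in two, giving one piece $z_3$ the column
\[
(\text{column $z_1$ of }T_2)+\zeta\,(\text{column $z_2$ of }I-T_2).
\]

We check Lemma~\ref{criterion} for $T_2$ and $T_3$, taking $z_1$, $z_2$ and the pieces of $w$ as markers. Let $\mathsf H$ be the inverse of $I$ minus the hidden block. Each series to be checked is a main term $t^h\mathsf H_{ij}$ plus a bounded number of errors $\pm t^{h+k}\mathsf H_{i'j'}$, or $\pm t^{h+k}$ in the case of a first passage series. Here $k\ge c-b$, and $(i',j')$ differs from $(i,j)$ only by changing indices within $\{y_1,y_2\}$. Prefixing or appending first passage paths and using (a), we see that the main term dominates any fixed multiple of the errors when $c$ is large.

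The only exceptions are the entries from $w'$ or its pieces to $z_2$, and from $z_2$ to $z_3$. In the former the main term is $t^{2c}(\mathsf H_{12}+\mathsf G_{11}-\mathsf G_{12})$. As $\mathsf H_{12}\equiv\mathsf G_{12}$ modulo $t^{2b}$, the bracket agrees with $\mathsf G_{11}$ up to degree $d$ and with $\mathsf H_{12}$ above degree $d$. So it is nonnegative and still dominates the errors. The latter entry is dual.

The construction in Lemma~\ref{criterion} keeps equal rows equal and equal columns equal. We can therefore amalgamate the pieces again, and Lemma~\ref{triangular} shows that $T_3$ yields a presentation of $X$ with the same markers $z_1,z_2$.

The vertices $z_1,z_2,z_3$ have equal classes. Multiplying the displayed row and column by the inverses of $I-T_1$ and $I-T_2$ gives, in the notation of Lemma~\ref{twins},
\[
g_{z_3z_i}=g_{z_iz_3}=g_{z_iz_i}=t^{2c}\mathsf G_{11}\qquad(i=1,2,3).
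\]
Applying that lemma twice gives a simple $\alpha$ which is marked from $z_2$ to $z_1$. It fixes the points of period less than $2c$. So $\varphi'=\alpha\varphi$ is marked at $z_1$ and fixes the points of period at most $n$. By (a) the hidden part is primitive, and its shift $Z$ contains $Z_0$.

\emph{Step 3: the restriction is inert.} Let $G_X$ and $G_Z$ be the column dimension modules tensored with $\Q$, and let $d_X$ and $d_Z$ be their orders over $\Q[t,t^{-1}]$. Then $d_Z/d_X=1+t^{2c}\mathsf G_{11}$. Up to a power of $t$ and a Laurent polynomial, $\mathsf G_{11}$ is $v(I-tA)^{-1}u$. So $d_Z/d_X=P/q$ with $P$ coprime to $q$, and hence to $d_X$. It also follows that $[z_1]$ has annihilator $(q)$.

Let $u_0\in G_Z$ be the class of the coupling into $z_1$. Then $G_Z/\langle u_0\rangle=G_X/\langle[z_1]\rangle$ has order $d_X/q$, so $\langle u_0\rangle$ has order $P$. By Lemma~\ref{marker}(3), the restriction fixes $u_0$ and acts on the quotient as $\varphi'$ does, that is, trivially. The two orders are coprime, so it acts trivially on $G_Z$. Dimension modules are torsion-free over $\Z$, so the restriction is inert.
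\end{proof}

\section{Controlled $K$-theory}\label{s4}

\subsection{Small words}
Fix $0<s<1$. Let $R$ be the ring of integer Laurent series $p=\sum p_kt^k$ with $\|p\|=\sum|p_k|s^k<\infty$. The norm of a matrix is the sum of the norms of its entries. Note that $\|p\|<s^k$ forces $\ord p>k$. So a sufficiently small $p$ is a product $t^ap'$ of two small elements, and
\begin{equation}\label{comm}
e_{ij}(p)=[e_{ih}(t^a),e_{hj}(p')]\qquad(h\ne i,j).
\end{equation}

An \emph{$\eps$-word} is a word in elementary matrices whose partial products are all within $\eps$ of $I$. It is \emph{closed} if its product is $I$. An \emph{$\eps$-homotopy} is a sequence of applications of the Steinberg relations passing only through $\eps$-words.

We use Vaserstein's identity: if $U=I+ab$ and $V=(I+ba)^{-1}$ for square matrices $a,b$, then in block form
\begin{equation}\label{vas}
U\oplus V=e_{21}(-bU^{-1})\,e_{12}(a)\,e_{21}(b)\,e_{12}(-aV).
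\end{equation}
In a fixed rank at least $3$, each of the following is a word of bounded length whose entries tend to $0$.
\begin{enumerate}
\item[(E1)] A conjugate of $e_{ij}(p)$, where $p\to0$, by a word of bounded length with bounded entries. This follows from the Steinberg relations and \eqref{comm}.
\item[(E2)] A matrix $W\oplus W^{-1}$, where $W\to I$. This follows from Whitehead's formula and (E1).
\item[(E3)] A matrix $W\in\SL_k(R)$, where $W\to I$. This follows from Gaussian elimination and \eqref{vas} for scalars.
\end{enumerate}
In (E1) and (E2) the word is over $\Z[t]$ if the data are.

Let $\G_N^k=E_k(\Z[t],t^N\Z[t])$ be the relative elementary group. For $k\ge5$, a matrix of rank $k$ lying in the stable relative elementary group lies in $\G^k_N$ \cite{BMS,Va}. Also, $\G^k_{2N}$ lies in the group generated by the $e_{ij}(t^a)$ with $a\ge N$ \cite{Ti}.

Let $G_N$ be the group of $k\times k$ matrices of \emph{real} power series of finite norm which have determinant $1$ and are congruent to $I$ modulo $t^N$. The substitutions $t\mapsto\tau t$, for $0\le\tau\le1$, contract $G_N$ to $I$. They do not increase $\|g^{-1}g'-I\|$, which we use to measure closeness.

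\begin{lem}\label{rounding}
Fix $k$, $N_0$ and $\delta>0$. For large $N$, every $g\in G_N$ is $\delta$-close to an element of $G_N\cap\SL_k(R)$, and indeed to an element of $G_N\cap\G^k_{N_0}$.
\end{lem}

\begin{proof}
For $j=N,N+1,\dots$, multiply $g$ on the right by $\exp(t^jY_j)$, where the real traceless matrix $Y_j$ is chosen to make the coefficient of $t^j$ integral. That coefficient already has integral trace, because the determinant is $1$ and the lower coefficients are integral. So the entries of $Y_j$ can be bounded by $k$. The product of the corrections converges and is within $O(s^N)$ of $I$. This proves the first claim.

Now join $I$ to $g$ in $G_N$ by small steps and round each point. The rounded $g$ is a product of elements of $\SL_k(R)$ close to $I$. By (E3) it is a word with entries of order at least $N_0$, if $N$ is large. Truncate these entries at a high degree.
\end{proof}

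\begin{prop}\label{generation}
For $k\ge5$ and $\eps>0$ there are $N$ and $\delta>0$ such that, if $W\in\G_N^k$ and $\|W-I\|<\delta$, then $W\oplus I_k$ is the product of an $\eps$-word over $\Z[t]$.
\end{prop}

\begin{proof}
Write $W$ as a word in the matrices $e_{ij}(\pm t^a)$ with $a\ge N/2$. Its partial products, followed by the step from $W$ to $I$, form a loop with small steps. Contract this loop by $t\mapsto\tau t$, using a fine subdivision in $\tau$. Round the resulting grid into $\SL_k(R)$ by Lemma~\ref{rounding}, leaving the rows $\tau=0,1$ unchanged. By (E3), label each new edge by a word of bounded length with small entries.

For large $N$ and small $\delta$, each face is then a closed $(\eps/8)$-word, and the step from $W$ to $I$ carries an $(\eps/8)$-word $w$. In the free group on the letters, the original word followed by $w$ is a product of conjugates of the face words.

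Truncate all entries at degree $\nu$ and let $\nu\to\infty$. We obtain $Ww_\nu=\prod hch^{-1}$, with a fixed number of factors. Each $h$ is a word of fixed length with bounded entries, and each $c$ tends to $I$ and is given by an $(\eps/4)$-word. Now
\[
hch^{-1}\oplus I=\big((h\oplus I)(c\oplus c^{-1})(h\oplus I)^{-1}\big)(I\oplus c).
\]
By (E1) and (E2) this is given by an $(\eps/3)$-word for large $\nu$. These factors tend to $I$, so their words followed by $w_\nu^{-1}$ form an $\eps$-word.
\end{proof}

\subsection{Small relations}

\begin{lem}\label{homology}
Let $k$ be sufficiently large. For each $N$ there is an $N'$ such that $H_2(\G^k_{N'})\to H_2(\G_N^{k+2})$ is zero.
\end{lem}

\begin{proof}
Put $\Lambda_N=\Z[t]/(t^N)$ and $\Sigma=\St_k(\Z[t])$. By stability \cite{vdK} and the equalities $K_i(\Z[t])=K_i(\Z)$, the kernel of $\Sigma\to\St_k(\Lambda_N)$ is $\G_N^k$, and $H_3$ of these Steinberg groups is $K_3$ of the rings \cite{We}. The bound on $k$ is independent of $N$. Also $H_2(\Sigma)=0$.

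The inverse system $H_1(\G_N^k)$ is pro-zero, since $\G_{4N}^k\subseteq[\G^k_N,\G^k_N]$. So is the system $K_3(\Lambda_N,(t))$. Indeed, these groups are torsion-free by \cite[Theorem~A]{AGH}. Rationally they are the groups $HC_2(\Q[t]/(t^N),(t))$ by \cite{Go}, and these lie in $t$-weights strictly between $N$ and $2N$. The Hochschild--Serre spectral sequence now shows that the coinvariants $H_2(\G_N^k)_\Sigma$ are pro-zero.

It remains to show that $E_k(\Z[t])$ fixes the image in $H_2(\G^{k+2}_N)$ of each class $h\in H_2(\G)$, where $\G=\G^k_{3N}$. Put $V=(t^{2N}\Z[t])^k$. Given cocycles $z_1,z_2\colon\G\to V$, embed $\G$ in $\G_N^{k+2}$ by
\[
W\longmapsto\begin{pmatrix}W&z_1(W)&z_2(W)\\0&1&0\\0&0&1\end{pmatrix}.
\]
Let $F(z_1,z_2)$ be the image of $h$ minus its image under the standard embedding.

The map $H_2(V^2)\to H_2(\G_N^{k+2})$ is zero. For it is generated by Pontryagin products of commuting elementary matrices, and by \eqref{comm} either one is a commutator in the centraliser of the other. The spectral sequence of $\G\ltimes V^2$, together with $H_1(\G,V^2)=H_1(\G,V)^2$, then gives $F(z_1,z_2)=F(z_1,0)+F(0,z_2)$.

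Conjugation by $e_{k+2,k+1}(-t^N)$ is inner, so $F(0,z)=F(t^Nz,z)$. Hence $F(t^Nz,0)=0$. Taking $z(W)=t^{-N}(I-W)y$ for $y\in\Z[t]^k$ shows that every $e_{i,k+1}(p)$ with $i\le k$ fixes the image of $h$. Dually, so does every $e_{k+1,i}(p)$. These matrices generate $E_{k+1}(\Z[t])$.
\end{proof}

\begin{thm}\label{relations}
For each $k$ there is a $k'$ with the following property. For every $\eps>0$ there is a $\delta>0$ such that every closed $\delta$-word of rank $k$ over $\Z[t]$ is $\eps$-homotopic to the empty word, over $\Z[t]$ and in rank $k'$.
\end{thm}

\begin{proof}
We may take $k$ large. Put $l=k+2$ and $k'=2l+1$. A small closed word of rank $2l$ commutes, up to a small homotopy, with each small letter $e_{ik'}(p)$ or $e_{k'j}(p)$. To see this, push the letter through the word: at each stage it is a small column or row, and at the end it is unchanged. By \eqref{comm} the word commutes with all sufficiently small letters. So for a small $\eps_1$, the $\eps$-homotopy classes of closed $\eps_1$-words of rank $2l$ form an abelian group $Q$, and conjugation by small words does not change these classes.

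By Proposition~\ref{generation} there are $N_0$ and $\delta_1$ such that each $W\in\G^l_{N_0}$ within $\delta_1$ of $I$ has an $(\eps_1/10)$-word $p(W)$ of rank $2l$. Choose these compatibly with inverses, using a single letter when $W$ is elementary. For pairwise $\delta_1$-close elements of $\G^l_{N_0}$, put
\[
c(g_0,g_1,g_2)=\big[p(g_0^{-1}g_1)\,p(g_1^{-1}g_2)\,p(g_2^{-1}g_0)\big]\in Q.
\]
This function is left invariant, and it vanishes on boundaries of $\delta_1$-small $3$-simplices.

Take $\delta_2$ much smaller than $\delta_1$. By Lemma~\ref{rounding}, choose $N$ such that $\G=\G^l_{N_0}\cap G_N$ is $\delta_2$-dense in $G_N$. Contract a cycle by $t\mapsto\tau t$, subdivide the prisms finely in $\tau$, and round the new vertices into $\G$. This shows that every loop in $\G$ with $\delta_2$-small steps bounds a chain of $10\delta_2$-small triangles. It also shows that every cycle of such triangles bounds a chain of $\delta_1$-small $3$-simplices. Hence the value of $c$ on a filling depends only on the loop. This value is additive and left invariant.

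Let $\G'$ be the subgroup generated by the $\delta_2$-small elements of $\G$. We have obtained a conjugation invariant homomorphism from the group of relations among these generators to $Q$. By Hopf's formula it induces a homomorphism $H_2(\G')\to Q$. Since $\G'$ contains $\G^l_{N_1}$ for large $N_1$, Lemma~\ref{homology} gives an $N_2$ such that this homomorphism vanishes on $H_2(\G^k_{N_2})$.

Let $w$ be a closed $\delta$-word of rank $k$, with $\delta$ sufficiently small. By \eqref{comm} we may assume that $w$ is a product of commutators of small letters in $\G^k_{N_2}$. Its value is then zero. Filling $w$ by the cone with vertex $I$ shows that its value is also $[w]$.
\end{proof}

\section{Signed presentations}\label{s5}

Fix a presentation of $X$ as in Proposition~\ref{reduction}, with marker $*$, hidden shift $Z$ and first return series $f$. Since $Z$ has smaller entropy than $X$, we can fix $s<1$ with $f(s)>1$ such that the hidden matrix evaluated at $s$ has spectral radius less than $1$. We call a matrix $C$ over $R$ \emph{subcritical} if $|C|(s)$ has spectral radius less than $1$.

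\subsection{Framed matrices}
Choose an aperiodic polynomial $f_0\ge0$ with $f_0(s)>1$, and an integer $k$ with $f_0+6t^k\le f$. The coefficients of $1/(1-f_0)$ grow faster than $s^{-j}$. So we can fix $0<\eta<1$ such that
\begin{equation}\label{room}
\|w\|<\eta\quad\Longrightarrow\quad |w|\le\frac{t^\kappa}{20(1-f_0)}\qquad(\kappa=0,k,2k).
\end{equation}

After expansions, $*$ carries the loops $f_0+6t^k$. Subdivide the last six by vertices $j^\pm$, for $j=1,2,3$, so that the edges $*\to j^-$ and $j^+\to *$ have length zero. We call these vertices \emph{ports}. Let the remaining loops outside $f_0$ run from $1^-$ to $1^+$ instead. Let the edges from $*$ to hidden vertices start at ports $j^-$, and let the edges from hidden vertices to $*$ end at ports $j^+$, using every port. This is again a presentation of $X$. Write $J$ for the set of hidden vertices, with as many isolated vertices added as we need.

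Let $M=I-C$ be a matrix over $\Lambda$ indexed by $J$, with $C$ subcritical. An \emph{extension} of $M$ is a signed matrix over $\Lambda$ obtained from this presentation as follows. The block on $J$ becomes $C$. The edges from $J$ to $j^+$ and from $j^-$ to $J$ become a column $u_j$ and a row $v_j$. The entries from $j^-$ to $l^+$ are changed so that the Schur complement of the block on $J$ stays the same. Thus these entries are $B_{jl}-v_jM^{-1}u_l$, for fixed series $B_{jl}\ge0$.

An \emph{adjustment at $j$} adds multiples of the $J$-columns of $I$ minus the extension to column $j^+$, and multiples of its $J$-rows to row $j^-$. A \emph{framed matrix} is a matrix $M$ with an extension, given up to adjustments. Since $M$ is invertible over $R$, adjustments bring $(u_j,v_j)$ arbitrarily close to any pair of vectors over $R$.

A \emph{step} is an equivalence $M\mapsto UMV$ which is triangular for some total order on $J$. It carries a pair $(u,v)$ to $(Uu,vV)$, and so it acts on framed matrices. A \emph{path} is a sequence of steps. A \emph{cell} is a closed path whose steps are triangular for one common order.

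Fix a large integer $a_1$, to be specified later. An \emph{attachment} for $M$ is a column $u$ and a row $v$ over $R$ such that:
\begin{enumerate}
\item[(i)] each entry has order at most $a_1$, a positive leading coefficient, and negative part of norm less than $\eta s^{a_1}$;
\item[(ii)] $\|v\|<\eta$ and $\|(I-|C|)^{-1}|u|\,\|<\eta$;
\item[(iii)] the negative part of $C_{il}$ has norm less than $\eta s^{\ord u_i+\ord v_l}$.
\end{enumerate}
A path is \emph{attached} if some attachment at its start remains an attachment when carried along it. This is an open condition. An extension is \emph{good} if each of its three pairs $(u_j,v_j)$ is an attachment.

\begin{lem}\label{positive}
Let $H$ be a nonempty union of pairs $\{j^-,j^+\}$. Every good extension is positive for the partition $(*\,|\,H\,|\,\mathrm{rest})$.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the first passage matrix when only $*$ is hidden. Its entry between two ports is the sum of some $t^\kappa/(1-f_0)$, a nonnegative series, and a series of norm less than $\eta$. By \eqref{room}, this entry dominates $10|w|$ whenever $\|w\|<\eta$. By Lemma~\ref{criterion}, the block on $\{*\}\cup H$ is equivalent to a presentation, which is primitive.

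Put $\mathsf G=(I-\mathcal A_H)^{-1}$. Since $\mathcal A_{pp}\mathsf G_{pq}\le\mathsf G_{pq}$, we have $|w|\mathsf G\le\mathsf G/10$ whenever $\|w\|<\eta$. By (i), an entry of an attachment has the form $x=t^a(1+p-w)$ with $p,w\ge0$ and $\|w\|<\eta$. For two such entries $x,x'$ it follows that
\[
x\mathsf G\ge\tfrac12t^a\mathsf G,\qquad x\mathsf Gx'\ge\tfrac12t^{a+a'}\mathsf G.
\]
So hiding $H$ adds only nonnegative series to the remaining entries of $\mathcal A$, and by (i) and (iii) these dominate the negative parts. By (ii), all cycles have positive length.

The growth rate $\lambda$ of the hidden block exceeds that of $f_0$. The nonzero entries of $\mathcal A$ joining $H$ to another vertex are therefore positive at $1/\lambda$. So all couplings pair positively with the Perron vectors, and Lemma~\ref{criterion} applies again.
\end{proof}

\subsection{The shift of a framed matrix}

\begin{prop}\label{functor}
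A framed matrix $M$ with an attachment determines a shift $\Phi(M)$. An attached step determines a conjugacy up to $\approx$, and an attached cell gives a simple automorphism.
\end{prop}

\begin{proof}
Take a good extension. For $H\subset H'$, the shifts given by Lemma~\ref{positive} are identified through the common refinement $(*\,|\,H\,|\,H'\setminus H\,|\,\mathrm{rest})$. These identifications are compatible along chains of inclusions, and there is a largest $H$. So we obtain one shift, which can be computed from any total order beginning with $*$ and a pair of ports.

An equivalence between good extensions which is triangular for such an order induces a conjugacy. By Lemma~\ref{triangular}, this does not depend on the order of the remaining vertices. For a step, or for an adjustment at $j$, it also does not depend on the initial pair $l\neq j$, since we can take $H$ to be the union of two such pairs.

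Two good extensions of a framed matrix are joined by three adjustments, one at each $j$. The intermediate extensions are good, because goodness is a condition on each pair separately. A loop made of adjustments at two of the pairs, and of steps triangular for a common order, is triangular for an order
\[
(*,\ \text{the third pair},\ J,\ \text{the two pairs}).
\]
It is therefore simple. Thus adjustments compose, commute with each other and commute with steps, up to $\approx$. All the assertions follow.
\end{proof}

Call a matrix \emph{standard} if it is diagonal with entries of the form $1$ or $1-t^m$, $m\geq 1$. The entries of standard matrices and their inverses are uniformly bounded.

\begin{lem}\label{attached}
\begin{enumerate}
\item A step or cell through matrices $I-C$, with $C\ge0$ subcritical over $R$, is attached if $a_1$ is large.
\item For each $k_0$ there is an $\eps>0$ with the following property. A path of length at most $k_0$ and rank at most $k_0$ is attached, for large $a_1$, if its matrices are within $\eps$ of a standard matrix and its accumulated factors are within $\eps$ of $I$.
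\end{enumerate}
The same holds for direct sums of the two kinds, and for perturbations of these smaller than a bound independent of the summand of the second kind.
\end{lem}

\begin{proof}
Let $U_h$ be the accumulated left factors. We treat $u$; the choice of $v$ is dual. In (1), put $u_i=1+\sum_h\sum_{l<i}|U_h|_{il}u_l$ recursively. Every entry of $U_hu$ is then at least $1$. Multiply $u$ by a large power of $t$ to obtain (ii).

In (2), let $w$ be the sum of the absolute values of all entries of all $U_h-I$, and put $u_i=t^{a_0}/(1-w)$. Every entry of $U_hu$ is then at least $t^{a_0}$. Choose $a_0$ to obtain (ii), and then $\eps$ to obtain (iii). The inequalities can be arranged with a fixed margin, which gives the last assertion.
\end{proof}

\begin{lem}\label{computes}
Let $\varphi$ be marked at $*$, with inert restriction $\psi$. If a closed path of presentations induces $\psi$ up to $\approx$, then it is a closed path of framed matrices, and its image under $\Phi$ is $\approx\varphi$ for large $a_1$.
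\end{lem}

\begin{proof}
By \eqref{inert} the classes of the $u_j$ and $v_j$ are preserved, so the framing closes up. These classes are positive and nonzero in the dimension modules of the mixing shift $Z$. So they remain positive after subtracting $t^a(1,\dots,1)$ for large $a$. Expansions make nonnegative representatives arbitrarily small. Hence, after factoring the steps into moves, we may use good extensions with all $u_j,v_j\ge0$.

Such extensions are $(*\,|\,\mathrm{rest})$-positive. By Lemma~\ref{triangular}, we may therefore compute $\Phi$ with orders of the form $(*,J,\text{ports})$. For these orders every adjustment is triangular, including the one back to the original presentation of $X$. The resulting automorphism of $X$ is marked at the ports, and it restricts to $\mathrm{id}\sqcup\psi$ on $X(f_0)\sqcup Z$, up to $\approx$.

By Lemma~\ref{marker}(1) and (2), $\psi$ has an extension marked at $*$ and the ports together. By Lemma~\ref{marker}(3), both our automorphism and $\varphi$ are $\approx$ this extension.
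\end{proof}

Call an index \emph{spare} if its row and column in $M$ are those of the identity matrix.

\begin{lem}\label{spare}
Let $z,z'$ be spare and let $c\ge1$. Multiplying $M$ by $e_{zz'}(-t^c)$ on the left, and then by its inverse on the right, induces a simple automorphism of $\Phi(M)$.
\end{lem}

\begin{proof}
The path adds an edge $z\to z'$ and removes it. Choose the couplings of $z,z'$ to stay nonnegative, and close the path by adjustments with pivots $z,z'$. Let $H'$ consist of $z$, $z'$ and the ports. As in Lemma~\ref{positive}, all the extensions are positive for $(*\,|\,H'\,|\,\mathrm{rest})$. So $H'$ can serve as the largest set in the proof of Proposition~\ref{functor}.

All the operations take place inside $\{*\}\cup H'$. By Lemma~\ref{marker}(3), it suffices to consider the automorphism of that block. There, both the operations and the passage to presentations use only the pivots $*$, $z$ and $z'$. So this automorphism is marked at the ports, and it is the identity on the hidden shift $X(f_0)$ up to $\approx$. Apply Lemma~\ref{marker}(3) again.
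\end{proof}

\section{Finite order generation}\label{s6}

We keep the notation of Section~\ref{s5}. Reserve a set $S\subset J$ of eight isolated indices. Fix an absolute constant $k_0$ much larger than the rank $k'$ given by Theorem~\ref{relations} for $k=16$. Let $\eps$ be given by Lemma~\ref{attached}(2). Fix $\delta$ much smaller than the constant given by Theorem~\ref{relations} for $k=16$ and a small multiple of $\eps$. These constants do not depend on $J$ or $a_1$.

\subsection{Negligible loops}
A \emph{state} is a sequence of framed matrices $M_\nu$ over $\Lambda$ converging to a matrix $M$ over $R$. A path over $R$ starting at $M$ \emph{lifts} to the state, by truncating its factors at degree $\nu$. All statements about states are meant for large $\nu$.

Two sequences of paths are \emph{equivalent} if they have the same ends, induce the same maps of cokernels, and give $\approx$ conjugacies under $\Phi$. A word is \emph{infinitesimal} if it has fixed length and its entries tend to $0$. A \emph{residual} path is a composite of infinitesimal words, acting on either side, and of lifts of closed $\delta$-words over $R$ in the indices $S$, acting on the right.

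A closed path over $R$ not involving $S$ is \emph{negligible} if its lift to every state with sufficiently many spare indices is equivalent to a residual path. The proof for a given automorphism uses only finitely many spare indices, and finitely many cells of the kind in Lemma~\ref{attached}(1). We choose $J$, and then $a_1$, large enough for these at the end.

Each Steinberg relation is a cell. So is the square commuting a left letter $e_{ij}$ with a right letter $e_{kl}$, unless $(i,j)=(k,l)$. In that case, if one of the letters is small, we rewrite it by \eqref{comm}. By Proposition~\ref{functor} and Lemma~\ref{attached}, we may therefore commute small left and right words and apply small homotopies to them. This holds on a block of at most $k_0$ indices where the matrix is nearly standard, and on all of $J$ for words and homotopies whose size tends to $0$.

\begin{lem}\label{normal}
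An infinitesimal word can be moved past an attached step, and remains infinitesimal. Negligible loops are closed under products, inverses, and conjugation by the paths of Lemma~\ref{attached} not involving $S$. Attached cells not involving $S$ are negligible.
\end{lem}

\begin{proof}
Choose an index $h$ not involved in the step. By \eqref{comm}, we may assume that each infinitesimal letter involves $h$. Put $h$ first or last in the order for the step. Then the letter, the step and the conjugated letter form a cell, which is attached by openness. Loops in $S$ commute with steps outside $S$, which gives the second assertion.

The total factors of a cell are $I$. So the lift of a cell can be closed by infinitesimal triangular letters, and it is then an attached cell over $\Lambda$.
\end{proof}

\begin{lem}\label{exact}
The following closed paths at a state are equivalent to the constant path, provided that their letters are infinitesimal, or are sufficiently small on a nearly standard block of at most $16$ indices and infinitesimal elsewhere.
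\begin{enumerate}
\item A word in spare indices on the left, followed by its inverse on the right.
\item The self-equivalences of $M\oplus I$ with factors $\big(e_{12}(MY),e_{12}(-Y)\big)$ or $\big(e_{21}(Y),e_{21}(-YM)\big)$, where the second block is spare.
\end{enumerate}
\end{lem}

\begin{proof}
After commuting left and right letters, (1) is a product of the loops in Lemma~\ref{spare} and their inverses. In (2) we may assume that $Y=t^aY'$ has a single nonzero column $z$, with $t^a$ and $Y'$ both small. Take a further spare index $z'$. The loop is the commutator of the corresponding loop for $Y'$, placed in column $z'$, with the loop (1) for $e_{z'z}(t^a)$. The other case is dual.
\end{proof}

\begin{lem}\label{small}
There is a $\delta_0>0$, independent of $J$ and $a_1$, with the following property. Suppose that a closed path of elementary steps involves only four indices outside $S$. Suppose that its matrices are direct sums of a fixed diagonal matrix $I-C$, with $C\ge0$, and of blocks on these four indices within $\delta_0$ of one standard matrix. Then the path is negligible.
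\end{lem}

\begin{proof}
First let $w$ be a sufficiently small closed word over $R$, in at most eight nearly standard indices outside $S$, acting on the right. Let $w'$ be its copy in $S$. The lift of $ww'^{-1}$ has product $W\oplus W^{-1}$ with $W\to I$. By (E2) this is also the product of an infinitesimal word, and by Theorem~\ref{relations} the two words are equivalent. So the lift of $w$ is equivalent to a residual path. If $w$ acts on the left, we copy it to spare indices in the same way and then move it to the right by Lemma~\ref{exact}(1).

Now consider a left step $M\mapsto eM$ of the given path. Put $V=M^{-1}e^{-1}M$, and choose a small word for $V$ by (E3). We claim that the loop consisting of $e$ on the left and this word on the right is negligible.

Write $e=I+(Mt^a)Y$ with $t^a$ and $Y$ small. By \eqref{vas}, $e\oplus V$ is a product of the left factors in Lemma~\ref{exact}(2). Truncating their parameters, and using Lemma~\ref{exact}(1) to cancel $V$, we get a closed path at the state which is equivalent to the constant path and whose left factor tends to $e$. Its right factor must tend to $V$. So our loop differs from it by small left and right words which are closed over $R$, together with infinitesimal words. The first paragraph proves the claim.

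We may thus replace every left step by a small right word. The path becomes a small closed right word, since its partial products are close to matrices $M_0^{-1}M_h$ with $M_0,M_h$ on the path. The first paragraph applies again.
\end{proof}

\subsection{The loop of an automorphism}

\begin{prop}\label{loop}
There is an $N$ such that every automorphism $\psi$ of $Z$ fixing the points of period at most $N$ is induced, up to $\approx$, by a negligible closed path of presentations.
\end{prop}

\begin{proof}
Call an orbit \emph{short} if its length is at most $N$. Fix a presentation of $Z$ with edges of length one, and pass to a higher block graph in which the short orbits are disjoint simple cycles. By the proof of Williams' decomposition theorem \cite[\S7.1]{LM}, $\psi$ is a sequence of splittings of this graph, followed by a graph isomorphism and a sequence of amalgamations back to it.

Perform these one vertex at a time, as in \S\ref{moves}. When a vertex of a short cycle is split, let the piece on the cycle keep its name. Since $\psi$ fixes the short orbits pointwise, these vertices end with their original names, and we rename the others. We obtain a closed path with the following properties.
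\begin{enumerate}
\item The short cycles have the same vertices throughout.
\item Every step is triangular for an order extending one fixed order on those vertices. We use only such orders below.
\item All entries of all the matrices $(I-C)^{-1}$ have norm at most a constant $c_0$, independent of $N$ and $\psi$. Indeed, the paths between two given vertices inject into the paths of the fixed presentation.
\end{enumerate}

\emph{Diagonal forms.} For an order $o$, Gaussian elimination is a step from $M=I-C$ to a diagonal matrix $D_o$. Its $i$th entry is $\prod(1-t^{|\gamma|})$, taken over the orbits $\gamma$ whose last vertex in $o$ is $i$. Hence $D_o=D_0\operatorname{diag}(q_i)$, where $D_0$ is a fixed standard matrix and the $q_i$ come from the long orbits. The sum of $s^{|\gamma|}$ over the long orbits tends to $0$ as $N\to\infty$. So all products of the $q_i$ are uniformly close to $1$ for large $N$.

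A step triangular for $o$ forms a cell with the two eliminations for $o$. Up to cells, our path is therefore conjugate to a product of paths $D_o\to M\to D_{o'}$, where $o$ and $o'$ differ by transposing adjacent vertices $i,j$. Eliminating everything else first, we may take $M$ to be the direct sum of a diagonal matrix and a block
\[
\begin{pmatrix}\alpha&-b\\-c&\beta\end{pmatrix},\qquad b,c\ge0.
\]
Call this path $\tau(b,c)$.

If $b$ and $c$ are both small, $\tau(b,c)$ is a small path on two indices, in the sense of Lemma~\ref{small}. In general $\|b\|,\|c\|\le c_0$. No short orbit passes through both $i$ and $j$, so $1-bc/\alpha\beta$ is a product over long orbits. Thus $\|b\|\|c\|=\|bc\|$ tends to $0$ uniformly as $N\to\infty$. By symmetry, assume that $\|c\|\le\|b\|$. Fix $a$ with $c_0s^a$ much smaller than $\delta_0$, and then take $N$ so large that $ct^{-a}$ and $bct^{-a}$ are much smaller than $\delta_0$.

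\emph{Making the transpositions small.} First consider $\tau(b,0)$. Replace $b$ by edges $i\to z\to j$ through a new vertex, with weights $bt^{-a}$ and $t^a$. Then $\tau(b,0)$ is the passage from the order $zij$ to $zji$. Up to cells, it equals the composite
\begin{equation}\label{hexagon}
zij\to izj\to ijz\to jiz\to jzi\to zji.
\end{equation}
The middle transposition is constant, and the last two are the inverses of the first two. The second is a small loop, negligible by Lemma~\ref{small}. So $\tau(b,0)$ is a commutator with a negligible loop, and is negligible.

For $\tau(b,c)$, replace $c$ by edges $j\to z\to i$ with weights $t^a$ and $ct^{-a}$. In \eqref{hexagon} the middle transposition is $\tau(b,0)$. The other four have off-diagonal weights
\[
(ct^{-a},0),\quad (t^a,\,bct^{-a}/\alpha),\quad (bt^a/\beta,\,ct^{-a}),\quad (t^a,0),
\]
and these are small. So, up to negligible loops, our path is conjugate to a product of small paths, each on two indices, between diagonal matrices $D_0\operatorname{diag}(q_i)$.

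\emph{Collecting the long orbits.} Fix a new index $\omega$. From each of these diagonal matrices, move the factors $q_i$ to $\omega$ one at a time. To do so, multiply on the right by a small word for $q_i^{-1}\oplus q_i$ in the indices $i,\omega$. The endpoint is always the same matrix, because the determinant is constant.

Interchanging two consecutive operations changes this path by a small loop on three indices. So, by Lemma~\ref{small}, their order does not matter up to negligible loops. Given a small path on $i,j$, collect the factors at $i$ and $j$ first, at both of its ends. This closes it to a small loop on $i,j,\omega$, after which the two collecting paths coincide. Hence the whole loop is negligible.
\end{proof}

\begin{prop}\label{residual}
A closed residual path at a constant state, which induces the identity on the cokernel, gives a simple automorphism.
\end{prop}

\begin{proof}
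By Lemma~\ref{normal}, we may write the path as an infinitesimal left word, an infinitesimal right word, and the lift $w$ of a closed $\delta$-word in $S$. Let $U,V$ be its total factors, and let $W$ be the product of $w$. All three tend to $I$.

By \eqref{inert}, $U=I+MY$ and $V=(I+YM)^{-1}$, where $Y=M^{-1}(U-I)$ is over $\Lambda$ and tends to $0$. Write $Y=t^aY'$, where $a\to\infty$ so slowly that $Y'\to0$. Then \eqref{vas} expresses $U\oplus V$ as an infinitesimal word over $\Z[t]$, which is a product of the left factors in Lemma~\ref{exact}(2).

In particular, $W$ is stably an infinitesimal word. So for each $N$ it lies in $\G^8_N$ when $\nu$ is large. By Proposition~\ref{generation}, it is the product of an $\eps_\nu$-word of rank $16$, with $\eps_\nu\to0$. By Theorem~\ref{relations}, we may replace $w$ by this word. Now the left and right words both have size tending to $0$.

Compose our path with the loop of Lemma~\ref{exact}(1) given by a spare copy of the word for $V$; the proof of that lemma applies to any word of size tending to $0$. The left factor becomes $U\oplus V$. Compose further with the inverses of the loops of Lemma~\ref{exact}(2) found above. Both factors are now exactly $I$. By Theorem~\ref{relations}, in the rank of all the indices used, both words are null-homotopic through homotopies of size tending to $0$. So the path is equivalent to the constant path.
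\end{proof}

We are now ready to prove the main result.

\begin{thm}\label{main}
Let $X$ be a mixing shift of finite type.
\begin{enumerate}
\item There is an $n$ such that every inert automorphism of $X$ fixing the points of period at most $n$ is simple. In particular, $\Simp(X)$ has finite index in $\Inert(X)$.
\item If $X$ is a full shift, then $\Inert(X)=\Simp(X)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) We may assume that $X$ is infinite. Take $n$ as in Section~\ref{s3}, and let $\varphi\neq\mathrm{id}$ be inert and fix the points of period at most $n$. By Proposition~\ref{reduction}, we may assume that $\varphi$ is marked, with inert restriction $\psi$ to $Z\supseteq Z_0$. This presentation determines $s$ and the integer $N$ of Proposition~\ref{loop}.

Apply Lemma~\ref{periodic} for $n<m\le N$. Simple automorphisms of $Z$ extend to simple marked automorphisms of $X$, so we may assume that $\psi$ fixes the points of period at most $N$. By Proposition~\ref{loop} and Lemma~\ref{computes}, $\varphi$ is $\approx$ the image under $\Phi$ of a negligible closed path of framed matrices. This path is equivalent to a closed residual path. The latter induces the identity on the cokernel, since $\psi$ is inert. By Proposition~\ref{residual}, $\varphi$ is simple.

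(2) Let $X$ have $q\ge2$ symbols. We correct the action of an inert automorphism on the points of least period $m$, for $m=1,\dots,n$ in turn. For $m=1$, permute the symbols. For $m\ge3$, the words $0^{m-1}1$ and $0^{m-2}11$ embed $Y_m$ in $X$. For $m=2$ and $q\ge3$, so do $01$ and $02$. In these cases Lemma~\ref{periodic} applies. For $m=q=2$ there is one orbit, and it is fixed pointwise because the gyration number is zero. Now apply (1).
\end{proof}

The full shift on $q$ symbols is a product of full shifts on prime numbers of symbols. A \emph{partial shift} shifts one of these factors. The partial shifts realise all order automorphisms of the dimension group $\Z[1/q]$, so we obtain the following.

\begin{cor}
The automorphism group of a full shift is generated by partial shifts and involutions. If the number of symbols is prime, it is generated by the shift and involutions.
\end{cor}

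\section{Application: Leavitt path algebras}\label{s7}

Let $E$ be a finite graph with primitive adjacency matrix $A\ne(1)$, let $X_E=X(tA)$, and let $K$ be a field. A graded automorphism of $\mg_E$ induces one of its Steinberg algebra $L_K(E)$. By \cite[\S5]{AHLS}, $K_0^{\gr}(L_K(E))=G'(tA)$, where the cylinder $Z(\mu)$ has class $t^{|\mu|}[r(\mu)]$. We call an automorphism of $\mg_E$ \emph{inner} if it is conjugation by a full compact open bisection of degree zero. It then acts on $L_K(E)$ as conjugation by a unit of degree zero.

The identification in the next theorem extends a correspondence studied for Cuntz algebras in \cite{CHS}.

\begin{thm}\label{leavitt}
The graded automorphisms of $\mg_E$ acting trivially on $K_0^{\gr}(L_K(E))$, taken modulo inner automorphisms, form a group isomorphic to $\Inert(X_E)$. The permutations of parallel edges in presentations of $X_E$ generate a subgroup of finite index in this group.

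If $E$ has one vertex and $q\ge2$ edges, so that $L_K(E)$ is the Leavitt algebra $L_K(1,q)$, these permutations generate the whole graded outer automorphism group of $\mg_E$. In particular, that group is generated by involutions.
\end{thm}

\begin{proof}
Graded automorphisms of $\mg_E$ correspond to eventual self-conjugacies $h$ of the path space $E^\infty$ \cite{CR}. By compactness, these are the homeomorphisms for which there is an automorphism $\varphi$ of $X_E$ with $h(x)_i=\varphi(x)_i$ for all $i$ beyond a fixed bound. The map $h\mapsto\varphi$ is a homomorphism. Its kernel consists of the maps changing boundedly many initial edges, which are the inner automorphisms. Comparing images of long cylinders shows that $h$ and $\varphi$ act identically on $G'(tA)$.

Conversely, let $\varphi$ be inert, and let $L$ be a coding range for $\varphi^{\pm1}$. For $|\mu|=2L$, the map $x\mapsto\varphi(x)_{[L,\infty)}$ is a homeomorphism of $Z(\mu)$ onto a compact open set $U_\mu$. Inertness gives $\sum_\mu t^L[U_\mu]=[E^\infty]$. Cut the sets $U_\mu$ into cylinders of one large length $\ell$. The equality says that the number of these cylinders ending at each vertex is the number of paths of length $L+\ell$ ending there. A bijection between them defines an $h$ mapping to $\varphi$.

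This proves the first assertion, and the second follows from Theorem~\ref{main}(1). For $L_K(1,q)$, the class of the identity generates $K_0^{\gr}$ as a $\Lambda$-module. So every graded automorphism acts trivially on it, and Theorem~\ref{main}(2) applies.
\end{proof}

\end{document}
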